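\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
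\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[Stable limits of asymptotically conical K\"ahler-Ricci flows]{Stable limits of the K\"ahler-Ricci flow on asymptotically conical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time limit of every immortal K\"ahler-Ricci flow starting from an asymptotically conical K\"ahler manifold. Such a manifold degenerates algebraically to its cone, and this degeneration has a stable limit $Z$ in the sense of Koll\'ar, Shepherd-Barron and Alexeev. We prove that $g(t)/t$ converges smoothly on the regular part of $Z$, without loss of volume. The limit is a gradient expander on one component of $Z$ and a K\"ahler-Einstein metric of finite volume on each of the others. In general it is not the expander attached to the cone by Conlon, Deruelle and Sun, even when the latter exists and is smooth.
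\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
We study the K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\partial_t\omega(t)=-\Ric(\omega(t))
\end{equation}
on manifolds with a conical end. Its forward self-similar solutions come from \emph{gradient expanders}: K\"ahler metrics $g$ with a real holomorphic gradient field $X$ such that $\frac12\mathcal L_Xg=\Ric(g)+g$. Extending examples of Feldman-Ilmanen-Knopf \cite{FIK}, Conlon-Deruelle \cite{CD} and Conlon-Deruelle-Sun \cite{CDS} showed that a K\"ahler cone is the asymptotic cone of a smooth expander exactly when its canonical model is smooth, and that the expander is then unique.

L.~Chen \cite{Ch1} proved that these expanders attract large perturbations. If $\omega$ is such an expander and $\omega+\ddb\psi_0$ is $JX$-invariant and suitably conical at infinity, then the flow from this metric is immortal, and after rescaling it tends to the expander of the new cone. There the complex manifold is assumed in advance to carry the limit. We ask what happens on an arbitrary manifold of the following kind.

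\begin{definition}\label{AC}
Let $(\cC,g_\cC,J_\cC)$ be a K\"ahler cone of dimension $n\ge2$, with compact connected link and radius function $r$. A complete connected K\"ahler manifold $(M,g_0,J)$ is \emph{asymptotically conical} (AC) with cone $\cC$ if a diffeomorphism $\Phi$ from $\{r>R\}$ to the complement of a compact set satisfies, for some $\nu>0$ and all $j\ge0$,
\[
|\nabla^j(\Phi^*g_0-g_\cC)|+|\nabla^j(\Phi^*J-J_\cC)|=O(r^{-\nu-j}).
\]
We call $M$ \emph{minimal} if $K_M\cdot\Gamma\ge0$ for every compact curve $\Gamma\subset M$.
\end{definition}

We identify the two ends through $\Phi$, and we fix a smooth function $\rho\ge1$ on $M$ equal to $r$ outside a compact set. The map $\Phi$ need not be holomorphic. For example, affine smoothings of cones are allowed, and they are minimal because they contain no compact curve.

One might expect the flow to approach the expander of its cone. We show that the limit remembers how $M$ deforms $\cC$, and we identify it.

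\subsection{Main results}
\subsubsection{The stable limit}
The holomorphic functions of polynomial growth on $M$ are filtered by their order of growth. This gives a torus-equivariant family which degenerates $M$ to its cone. After a base change, we take the canonical model of the total space and call its central fibre $Z$ the \emph{stable limit} of $M$ (Definition \ref{stable}). It is a reduced, semi-log-canonical variety with ample canonical class, and
\[
Z=Z_0\cup Z_1\cup\dots\cup Z_l,\qquad l\ge0.
\]
The component $Z_0$ contains $\cC\setminus\{o\}$, where $o$ is the apex, as the complement of a compact set. The other components are projective. The function $r$ extends by zero to $Z$, and $r\partial_r$ extends to a real holomorphic vector field $X$.

\subsubsection{Statement of main theorems}
Throughout, $g(t)$ is the maximal complete solution of \eqref{KRF} with $g(0)=g_0$ whose curvature is bounded on compact time intervals. It is immortal precisely when $M$ is minimal (Theorem \ref{D}).

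\begin{mtheorem}[Convergence theorem]\label{A}
Let $(M,g_0)$ be a minimal AC K\"ahler manifold with stable limit $Z$. There is a K\"ahler metric $g_Z$ on $Z_\reg$, depending only on $Z$ and $g_\cC$, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item There are open embeddings $\Theta_t$ into $M$, whose domains exhaust $Z_\reg$, such that as $t\to\infty$,
\[
\Theta_t^*\big(t^{-1}g(t)\big)\to g_Z,\qquad \Theta_t^*J\to J_Z\qquad\text{in }C^\infty_{\rm loc}(Z_\reg),
\]
and $\Theta_t^*\rho/\sqrt t\to r$ locally uniformly.
\item On $Z_0\cap Z_\reg$, the metric $g_Z$ is a gradient expander with soliton field $X$, and $|\nabla^j(g_Z-g_\cC)|=O(r^{-2-j})$ at infinity for all $j$. On each $Z_i\cap Z_\reg$ with $i\ge1$, it satisfies $\Ric(g_Z)=-g_Z$ and has finite volume.
\item No volume is lost: for all $A,\eta>0$ there is a compact set $K\subset Z_\reg$ with
\[
\limsup_{t\to\infty}\Vol_{t^{-1}g(t)}\big(\{\rho\le A\sqrt t\}\setminus\Theta_t(K)\big)\le\eta .
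\]
\end{enumerate}
\end{mtheorem}

There is no assumption of symmetry, on the K\"ahler class, or on the curvature for $t>0$, and the cone may be irregular. The first consequence is a global stability theorem.

\begin{mcor}\label{B}
If $Z$ is smooth, then $|\Rm(g(t))|\le C/t$. Moreover, for every $x\in M$, $(M,t^{-1}g(t),x)$ converges in the pointed Cheeger-Gromov sense to the expander of \cite{CDS} with cone $(\cC,g_\cC)$. This applies whenever $M$ is the smooth canonical model of $\cC$ and $\Phi$ is the inverse of the resolution map.
\end{mcor}

The last case contains the convergence statement of \cite{Ch1}, without its rate, and removes its Killing and cohomological conditions.

Reducible limits occur in simple examples. Let $\overline M$ be a projective manifold of dimension $n\ge2$, and let $D=\{\sigma_D=0\}$ be a smooth ample divisor with normal bundle $N_D$. Give $\mathcal O(D)$ a metric of positive curvature. For $\kappa>0$, the form $\omega^\kappa=\frac12\ddb|\sigma_D|^{-2\kappa}$ is a K\"ahler metric on $\overline M\setminus D$. A tubular neighbourhood of $D$ shows that it is AC, and that $\cC\setminus\{o\}$ is $N_D^{-1}$ minus its zero section.

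\begin{mtheorem}[Thick-thin decomposition]\label{Cthm}
Suppose that $K_{\overline M}+D$ is ample. Let $\omega_0$ be a K\"ahler metric on $M=\overline M\setminus D$ that is asymptotic to $\omega^\kappa$ at a polynomial rate, with all derivatives. Then $Z=N_D^{-1}\cup_D\overline M$ and $|\Rm(g(t))|\le C/t$. Furthermore:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $t^{-1}g(t)$ converges locally smoothly on $M$ to the complete K\"ahler-Einstein metric of \cite{Kob,TY};
\item if $\rho(x_t)\to\infty$ and $\rho(x_t)/\sqrt t\to0$, then the volume of the unit ball of $t^{-1}g(t)$ at $x_t$ tends to $0$;
\item if $\rho(x_t)/\sqrt t$ stays in a compact subset of $(0,\infty)$, then every pointed limit of $(M,t^{-1}g(t),x_t)$ is, up to the base point, one and the same complete gradient expander on $\cC\setminus\{o\}$. It has a conical end and a cusp end of Poincar\'e type.
\end{enumerate}
\end{mtheorem}

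\begin{remark}
In Theorem \ref{Cthm} the total space of $N_D^{-1}$ is a smooth canonical model of $\cC$, because $K_D+N_D$ is ample. So the smooth expander of \cite{CDS} exists, but the flow does not converge to it. The simplest example is $\{x^4+y^4+z^4=1\}\subset\C^3$ with the induced metric. More generally, one can take the Milnor fibre of any homogeneous polynomial of degree at least $n+2$ on $\C^{n+1}$ with an isolated critical point.
\end{remark}

\begin{mtheorem}[Long time existence theorem]\label{D}
The flow starting from an AC K\"ahler manifold is immortal if and only if the manifold is minimal.
\end{mtheorem}

\begin{remark}
We do not treat flows with finite-time singularities, and we obtain no rate of convergence. In the generality of Theorem \ref{A} we do not describe the metric completion of $g_Z$ along $\Sing Z$.
\end{remark}

\subsection{Related work}
On a compact manifold with nef and big canonical bundle, $g(t)/t$ converges to the K\"ahler-Einstein metric of the canonical model \cite{Cao,Ts,TZ}. Theorem \ref{A} is the AC counterpart of this result, with the new feature that the limit lives on a degeneration of the manifold. In this respect it resembles the Fano case \cite{CSW}.

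The closest work is that of Lott and Zhang \cite{LZ2}, who studied the flow on $\overline M\setminus D$ with conical asymptotics. They showed that any asymptotic expansion at infinity of a parabolic blowdown limit is that of a \emph{formal} gradient expander. Under Definition \ref{AC}, Theorem \ref{A} shows that the blowdown of an immortal flow is unique, is a true soliton, and extends over the whole stable limit. Recent work of Chen \cite{Ch2} treats non-conical initial data on the manifold underlying a smooth expander. Chen, Hallgren and Lavoyer \cite{CHL} treat flows out of conical singularities modelled on smooth expanders.

The degeneration of an AC manifold to its cone appears in \cite{CH2,DS} in the Ricci-flat case. Our passage to a stable limit is the construction of Koll\'ar and Shepherd-Barron \cite{KSB}, with the base change of Abramovich and Karu \cite{AK}. For compact K\"ahler-Einstein manifolds, convergence along stable degenerations is due to Tian \cite{Ti}, Song \cite{So} and Song-Sturm-Wang \cite{SSW}, among others, and the limiting metrics were constructed in \cite{BG}. Barriers with arbitrarily small logarithmic poles go back to Tsuji \cite{Ts}. The form of estimate that we prove is modelled on \cite{So}.

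\subsection{Strategy of proof}
We regard the rescaled flows $\lambda^{-2}g(\lambda^2t)$ as flows on the fibres of the stable family. Log canonicity of the family yields a subsolution of the complex Monge-Amp\`ere flow which is uniform in $\lambda$. For the supersolution we must compare the initial metric with the geometry of the family. Algebraicity bounds the cost of this by $O(\log\lambda)$, which the factor $\lambda^{-2}$ absorbs. Every subsequential limit then solves an initial value problem on $Z_\reg$ that has only one solution. This uniqueness gives full convergence, self-similarity and the Killing symmetry.

\subsection{Outline of proof}
Section \ref{s2} constructs $Z$ and the barriers. Section \ref{s3} controls the flow at spatial infinity. Theorem \ref{D} is proved in Section \ref{s4}. Theorem \ref{A} and its applications are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}
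We write $\Ric(\omega)=-\ddb\log\omega^n$ and $\omega_\cC=\ddb(r^2/2)$. Positive constants $C,c$ may change from line to line. We fix $0<a<\min\{\nu,1\}$.

\subsection{Cones and plurisubharmonic functions}
With its apex, $\cC$ is a normal affine variety \cite[Theorem 2.4]{CDS}. The flow of $\xi=J_\cC r\partial_r$ is dense in a compact torus $\T_c$ of holomorphic isometries, whose complexification $\T$ acts on $\cC$. The coordinate ring $\cR_\cC$ is graded by the characters $\alpha$ of $\T$, and a function of weight $\alpha$ is homogeneous of degree $\langle\alpha,\xi\rangle\ge0$. Only finitely many independent functions have degree below a given bound. By density, $\xi$ lies in no proper rational subspace of the Lie algebra of $\T_c$, so the degree determines the weight. Let $\tau_\lambda\in\T$ be the dilation with $\tau_\lambda^*r=r/\lambda$.

\begin{lemma}\label{psh}
There is a smooth plurisubharmonic (psh) function $p$ on $M$ such that $p=\rho^{2-a}$ and $\ddb p\ge c\rho^{-a}\omega_0$ outside a compact set. There are also smooth functions $p_\pm=\rho^2/2+O(\rho^{2-a})$ with the following properties:
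\begin{enumerate}
\item $\beta:=\omega_0-\ddb p_-$ is nonnegative, and $|\beta|_{g_0}=O(\rho^{-a})$;
\item $p_+$ is psh, and $\ddb p_+\ge\omega_0$ outside a compact set.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequality $\ddb r^{2-a}\ge cr^{-a}\omega_\cC$ on the cone persists far out on $M$. To obtain $p$, compose with a convex increasing function that is constant for small arguments and the identity for large ones. Let $p_0$ equal $\rho^2/2$ near infinity and be supported where $p$ is strictly psh. Then $\omega_0-\ddb p_0=O(\rho^{-\nu})$, and we take $p_\pm=p_0\pm Cp$ with $C$ large.
\end{proof}

We shall use Hironaka's Chow lemma \cite{Hir}, combined with resolution of singularities, in the following form. If a proper modification $M\to M'$ is biholomorphic over the complement of a compact analytic set $S$, then some coherent ideal on $M'$ with zeros in $S$ has a smooth blow-up that dominates $M$.

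\subsection{Holomorphic functions of polynomial growth}
Let $\cR$ be the ring of holomorphic functions of polynomial growth on $M$.

\begin{lemma}\label{leading}
Every nonzero $f\in\cR$ satisfies $f=h+O(r^{d-\eta})$, with corresponding bounds on all derivatives, for some $\eta>0$ and some nonzero $h\in\cR_\cC$ homogeneous of degree $d$. Every nonzero homogeneous $h\in\cR_\cC$ of sufficiently large degree is such a leading term.
\end{lemma}
\begin{proof}
Let $d$ be the infimum of the exponents $d'$ with $f=O(r^{d'})$. The maximum principle gives $d\ge0$. Since $f$ is harmonic, elliptic estimates give $\Delta_\cC f=O(r^{d-2-\nu/2})$. The weighted theory of the Laplacian on a cone (see \cite[Section 2]{CH1}) provides $v=O(r^{d-\eta})$ with $\Delta_\cC v=\Delta_\cC f$ on the end. Expanding $f-v$ in homogeneous harmonic functions and decreasing $\eta$, we get $f=h+O(r^{d-\eta})$ with $h$ of degree $d$. Here $h\ne0$ by the choice of $d$. The equation $\bar\partial_Jf=0$ gives $\bar\partial h=O(r^{d-1-\eta'})$ for some $\eta'>0$, so $\bar\partial h=0$ by homogeneity.

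For the converse, put $\omega^T=\ddb\log r^2\ge0$ on $\cC$. Since $\Ric(\omega_\cC)$ vanishes on $r\partial_r$ and $\xi$, we have $\Ric(\omega_\cC)\ge-C\omega^T$. For large $r$,
\[
\ddb(\log r^2+r^{-a})\ge c(\omega^T+r^{-2-a}\omega_\cC).
\]
On $M$ these inequalities hold up to errors $O(r^{-2-\nu})$. As in Lemma \ref{psh}, extend $\log\rho^2+\rho^{-a}$ to a psh function $\phi_1$ on $M$.

The manifold $M$ is $1$-convex, hence a modification of a Stein space at finitely many points. The Chow lemma therefore gives a function with logarithmic poles on a compact set whose complex Hessian dominates any given multiple of $\omega_0$ on any given compact set. Cut it off further out to obtain a compactly supported function $\phi_2$. We can arrange that, for all large real $k$, the weight $\phi=k\phi_1+\phi_2$ satisfies
\[
\ddb\phi+\Ric(\omega_0)\ge c\rho^{-2-a}\omega_0\quad\text{on }M.
\]
Let $h$ have large degree $d$, take $k=d+n-\nu/2$, and let $\chi$ be a cutoff supported far out and equal to $1$ near infinity. Since $\bar\partial(\chi h)=O(\rho^{d-1-\nu})$ and $a<\nu$, the H\"ormander-Demailly estimate \cite{Dem} solves $\bar\partial v=\bar\partial(\chi h)$ with
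\[
\int|v|^2e^{-\phi}\le C\int\rho^{2+a}|\bar\partial(\chi h)|^2e^{-\phi}<\infty .
\]
Interior estimates on balls of radius $c\rho$ give $v=O(\rho^{d-\nu/2})$. Take $f=\chi h-v$.
\end{proof}

The leading terms span a graded subalgebra $\cR'\subset\cR_\cC$ of finite codimension. It is finitely generated by the Artin-Tate lemma. The map $\cC\to\cC':=\Spec\cR'$ is a homeomorphism, and an isomorphism away from the apex.

Choose $f_1,\dots,f_N\in\cR$ whose leading terms $h_i$ have degrees $d_i>0$ and generate $\cR'$. Let $\T$ act on $\C^N$ with the weights of the $h_i$, so that $\cC'\subset\C^N$ is invariant. Subtracting leading terms repeatedly shows that an element of $\cR$ of degree $d$ is a polynomial in the $f_i$ whose monomials have weighted degree at most $d$. Hence $V:=\Spec\cR$ is an irreducible subvariety of $\C^N$. The ideal of $\cC'$ is spanned by the top-degree parts of the elements of the ideal of $V$. In particular $\dim V=n$.

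Put $F=(f_1,\dots,f_N)$. On compact subsets of $\cC\setminus\{o\}$ we have
\begin{equation}\label{Fconv}
\tau_\lambda\circ F\circ\Phi\circ\tau_\lambda^{-1}\longrightarrow(h_1,\dots,h_N)\quad\text{smoothly as }\lambda\to\infty.
\end{equation}
So $F$ is proper and is an embedding outside a compact set. Its image is an $n$-dimensional analytic subset of $V$, and thus equals $V$. Consequently $F\colon M\to V$ is a proper modification, biholomorphic over the complement of a finite set.

\subsection{The stable limit}
Let $k=\dim\T$. By a \emph{base} we mean a space $U=\C^k$, with coordinates $s_i$, on which a finite cover of $\T$ acts through a basis $e_1,\dots,e_k$ of its characters with $\langle e_i,\xi\rangle>0$. We still call this cover $\T$, and we identify it with $(\C^*)^k\subset U$. Thus $U$ is the toric variety of a regular cone $\Sigma$ with $\xi$ in its interior, and $\tau_\lambda\to0$ in $U$. As $\xi$ lies in no proper rational subspace, regular subdivision allows us to choose $\Sigma$ inside any open cone containing $\xi$. Define
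\[
\cV=\overline{\{(\tau v,\tau):v\in V,\ \tau\in\T\}}\subset\C^N\times U,\qquad H=\operatorname{div}(s_1\cdots s_k).
\]

\begin{lemma}\label{Vfam}
If $\Sigma$ is small enough, then the fibre of $\cV$ over $0$ is the reduced scheme $\cC'$, and $\cV\to U$ is smooth along $\cC\setminus\{o\}$.
\end{lemma}
\begin{proof}
Choose finitely many polynomials vanishing on $V$ whose top-degree parts generate the ideal of $\cC'$. Write one of them as $\sum P_\alpha$, with top weight $\alpha_0$. Then $\sum\tau^{\alpha_0-\alpha}P_\alpha(z)$ vanishes on $\cV$ over $\T$. For small $\Sigma$, each $\tau^{\alpha_0-\alpha}$ with $\alpha\ne\alpha_0$ is a nonconstant monomial in $s$. So the central fibre is a subscheme of $\cC'$, and it has full support by \eqref{Fconv}. Since $\dim\cV=n+k$, smoothness follows at the smooth points of $\cC'$.
\end{proof}

By \cite{BCHM}, a resolution of $\cV$ has a canonical model $\cZ$ over $\cV$. The morphism $\cZ\to\cV$ is projective, birational and $\T$-equivariant, and it is an isomorphism over $\cV_\reg$. The variety $\cZ$ has canonical singularities, and $K_\cZ$ is ample. Over $\T$ we have $\cZ=\widehat M\times\T$, where $\widehat M\to V$ is the canonical model of a resolution of $V$.

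\begin{prop}\label{reduction}
The base can be chosen so that $(\cZ,H)$ is log canonical. The central fibre $Z$ is then reduced, semi-log-canonical and of pure dimension $n$, and $\cZ\to U$ is flat along $Z$.
\end{prop}
\begin{proof}
We follow \cite{AK}. Take an equivariant log resolution $\cY_0$ of $(\cV,H)$, and let $D_0$ be the reduced preimage of $H$. The vector fields of the action are tangent to $D_0$ and project to the fields $s_i\partial_{s_i}$. So the forms $d\log s_i$ are pointwise independent in $\Omega^1(\log D_0)$, and $\cY_0\to U$ is locally a toric morphism. It is described by finitely many cones $\mathfrak c=\R_{\ge0}^m$, one for each stratum of $D_0$, with integral linear maps $\pi\colon\mathfrak c\to\Sigma$ such that $\pi^{-1}(0)=\{0\}$.

The point $\xi$ is on the boundary of no $\pi(\mathfrak c)$. Choose a regular cone $\Sigma'\ni\xi$ such that, for each $\mathfrak c$, the set $\Sigma'\setminus\{0\}$ either misses $\pi(\mathfrak c)$ or lies in its interior. Replace the lattice of $U$ by a multiple $\Lambda'$ that is contained in $\pi(\mathbb Z^m)$ whenever $\pi$ is a linear isomorphism. This defines a new base $U'$, with boundary $H'$. The normalized base change $\cY_1$ is locally toric, with cones $\mathfrak c\cap\pi^{-1}\Sigma'$ and lattices $\pi^{-1}\Lambda'$.

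An extremal ray of such a cone passes through the relative interior of a face $\mathfrak c_0$ of $\mathfrak c$. By the choice of $\Sigma'$, the map $\pi$ is surjective on the span of $\mathfrak c_0$. Extremality forces it to be injective there, and to send the ray to an extremal ray of $\Sigma'$. By the choice of $\Lambda'$, primitive generators correspond. Hence $H'$ pulls back to the reduced toric boundary, so $(\cY_1,H')$ is log canonical.

As $H'$ is Cartier and $\cY_1\setminus H'$ is smooth, $\cY_1$ has canonical singularities. Its canonical model is therefore the variety $\cZ$ for the base $U'$. Passing to the canonical model does not decrease discrepancies, and $H'$ is principal. So $(\cZ,H')$ is log canonical.

Finally, $\cZ$ is Cohen-Macaulay. Applying adjunction successively to the Cartier divisors $\{s_i=0\}$ gives the assertions about $Z$; see \cite[Theorem 4.54]{Kol}.
\end{proof}

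\begin{definition}\label{stable}
The central fibre $Z$ in Proposition \ref{reduction} is the \emph{stable limit} of $M$.
\end{definition}

The map $Z\to\cC'$ is projective, and it is an isomorphism away from the apex. This gives the decomposition of $Z$ described in the introduction. Let $B\subset\cZ$ be the locus where $\cZ\to U$ is not smooth. It is $\T$-invariant, its intersection with $Z$ is $\Sing Z$, and over $\T$ it is $\Sing\widehat M\times\T$.

\begin{remark}
The limit does not depend on the choices. Two systems of generators are polynomials in one another, with no terms of higher degree, so they define isomorphic families $\cV$ over a small common base. By \cite[Theorem 4.54]{Kol}, log canonicity of $(\cZ,H)$ is equivalent to local stability of the family, which is preserved by base change. The pullback of $\cZ$ to a smaller base thus has canonical singularities and ample canonical class, so it is again the canonical model.
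\end{remark}

\subsection{Reference forms and barriers}
Choose $m\ge1$ and $\T$-eigensections $\sigma_0,\dots,\sigma_P$ that generate $mK_{\cZ/U}$ and embed $\cZ$ in $\P^P\times\C^N\times U$. Put
\[
\mu=e^{|z|^2}\Big(\sum|\sigma_j|^2\Big)^{1/m},\qquad \theta=\tfrac1m\omega_{FS}+\ddb(|z|^2+|s|^2).
\]
On the smooth part of each fibre, $\mu$ is a volume form and $\ddb\log\mu=\theta$. The form $\theta$ is the restriction of an ambient K\"ahler metric of bounded curvature. On each compact set $\cK\subset\cZ$ we have, along the fibres,
\begin{equation}\label{thetamu}
\theta^n\le C\mu .
\end{equation}
Indeed, $\theta^n$ is locally bounded by a finite sum of terms $|d\zeta_1\wedge\dots\wedge d\zeta_n|^2$, where the $\zeta_i$ are ambient holomorphic coordinates. By normality of $\cZ$, the $m$-th power of each such form is a regular section of $mK_{\cZ/U}$.

Since $(\cZ\setminus B,H)$ is a simple normal crossing (snc) pair, functorial resolution \cite{BM} gives an equivariant projective morphism $\pi\colon\cY\to\cZ$ with the following properties. The variety $\cY$ is smooth, $\pi$ is an isomorphism over $\cZ\setminus B$, the set $E=\pi^{-1}(B)=\bigcup E_j$ is a divisor, and $D_\cY=E\cup\pi^{-1}(H)$ is snc. Some effective divisor $E'$ with support $E$ has $-E'$ relatively ample.

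Let $\ell$ be the logarithm of the squared norm of the defining section of $E'$, for a Hermitian metric such that $C\pi^*\theta+\ddb\ell$ extends to a K\"ahler form on $\cY$. We view $\ell$ as a function on $\cZ$, smooth off $B$ and tending to $-\infty$ at $B$. For $\tau\in\T$, the difference $\tau^*\ell-\ell$ is locally bounded.

\begin{lemma}[Barrier function]\label{barrier}
Let $\cK\subset\cZ$ be compact. For every small $\epsilon>0$ there is a smooth function $\psi_\epsilon$ on $\cZ\setminus B$ such that, on $\cK\setminus B$ and along every fibre including $Z$,
\[
|\psi_\epsilon-\epsilon\ell|\le C,\qquad \theta+\ddb\psi_\epsilon\ge\tfrac12\theta,\qquad(\theta+\ddb\psi_\epsilon)^n\ge c_\epsilon e^{\psi_\epsilon}\mu .
\]
\end{lemma}
\begin{proof}
We work over a compact neighbourhood of $\cK$. Let $\varsigma_j$ define $E_j$, with $|\varsigma_j|\le1$, and set
\[
\psi_\epsilon=\epsilon\ell+\eta\sum_j|\varsigma_j|^{2\epsilon/n}.
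\]
Fix a K\"ahler form $\omega_\cY$ and put $\omega_E=\omega_\cY+\sum_ji\partial\log|\varsigma_j|^2\wedge\bar\partial\log|\varsigma_j|^2$. This is a Hermitian metric on $T\cY(-\log E)$. For $\eta\ll\epsilon$, direct differentiation gives
\begin{equation}\label{conical}
\theta+\ddb\psi_\epsilon\ge\tfrac12\theta+c\prod_j|\varsigma_j|^{2\epsilon/n}\,\omega_E .
\end{equation}

As in Proposition \ref{reduction}, the forms $d\log s_i$ are pointwise independent on $T\cY(-\log D_\cY)$. Their common kernel $\mathcal T$ is a bundle of rank $n$, which over $\T$ is the tangent bundle of the fibres. We claim that $\mathcal T\to T\cY(-\log E)$ is injective at every point $y$.

Along a component of $D_\cY$ not contained in $E$, exactly one $s_i$ vanishes, and it does so to first order. Two such components with the same $i$ could only meet inside $E$, which the snc condition forbids. Let $x_1,\dots,x_b$ be local equations of those components that pass through $y$. They correspond to distinct indices $i$. The kernel of $T\cY(-\log D_\cY)\to T\cY(-\log E)$ at $y$ is spanned by the $x_j\partial_{x_j}$, and the corresponding forms $d\log s_i$ are a dual basis. This kernel therefore meets $\mathcal T_y$ trivially, which proves the claim.

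Thus $\omega_E$ is a Hermitian metric on $\mathcal T$, and $\det\mathcal T^*=K_\cY+D_\cY$. Since $(\cZ,H)$ is log canonical, the $\sigma_j$ pull back to regular sections of $m(K_\cY+D_\cY)$. Hence $\mu\le C\omega_E^n$ along the fibres over $\T$. Finally $e^\ell\le C\prod|\varsigma_j|^2$, so \eqref{conical} gives the volume inequality over $\T$. It extends to all of $\cK\setminus B$ by continuity.
\end{proof}

\section{Shi's solution}\label{s3}
The solution $g(t)$ exists and is unique and K\"ahler by \cite{Shi,CZ}. Let $R_\omega=\tr_\omega\Ric(\omega)$.

\begin{lemma}\label{infinity}
As long as the flow exists, $R_{\omega(t)}\ge-n/t$. Moreover, there are constants $C_*$ and $C_j$ such that
\[
|\nabla^j(g(t)-g_0)|_{g_0}\le C_j\,t\rho^{-2-j}\qquad\text{wherever }\rho^2\ge C_*(1+t).
\]
\end{lemma}
\begin{proof}
The first bound follows from $\partial_tR_\omega\ge\Delta_\omega R_\omega+R_\omega^2/n$. Far out, a $g_0$-ball of radius $c\rho$ has volume at least $c'\rho^{2n}$, and $|\nabla^j\Rm(g_0)|\le C_j\rho^{-2-j}$ on it. Perelman's pseudolocality theorem, in the form \cite[Theorem 1.2]{Lu}, gives $|\Rm(g(t))|\le C\rho^{-2}$ on a smaller ball for $t\le\rho^2/C_*$. Shi's local estimates with initial derivative bounds \cite[Theorem 3.29]{MT} then give $|\nabla^j\Rm(g(t))|\le C_j\rho^{-2-j}$. Now integrate \eqref{KRF} in time.
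\end{proof}

We shall also use the interior estimates of Sherman and Weinkove \cite{SW}. If a solution of \eqref{KRF} is uniformly equivalent to the Euclidean metric on a coordinate ball during a time interval, then all its derivatives are bounded on a smaller ball and a later subinterval.

\section{Proof of long time existence theorem \ref{D}}\label{s4}
\begin{lemma}\label{crepant}
If $M$ is minimal, then $F$ factors through a holomorphic map $q\colon M\to\widehat M$ with $K_M=q^*K_{\widehat M}$. This map is biholomorphic over $\widehat M_\reg$.
\end{lemma}
\begin{proof}
An ideal on $V$ with finite zero set is algebraic. So the Chow lemma gives a projective resolution $W\to V$ with morphisms $\pi_1\colon W\to M$ and $\pi_2\colon W\to\widehat M$. Write $K_W=\pi_1^*K_M+G_1=\pi_2^*K_{\widehat M}+G_2$, where $G_i\ge0$ is $\pi_i$-exceptional, and put $G=G_2-G_1$.

The divisor $-G$ is $\pi_1$-nef and $\pi_{1*}G\ge0$, so $G\ge0$ by the negativity lemma \cite[Lemma 3.39]{KM}. By minimality $G$ is $\pi_2$-nef, and $\pi_{2*}G\le0$, so $G\le0$. Thus $\pi_1^*K_M=\pi_2^*K_{\widehat M}$. As $K_{\widehat M}$ is ample, $\pi_2$ contracts the fibres of $\pi_1$, which gives $q$. Over $\widehat M_\reg$ the Jacobian of $q$ has no zeros.
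\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
A compact curve $\Gamma$ has area $\int_\Gamma\omega_0+2\pi t\,K_M\cdot\Gamma$ at time $t$, so minimality is necessary.

For the converse we use the criterion of \cite[Theorem 4.1]{LZ1} and \cite[Theorem 2.2]{CLT}. The flow exists on $[0,T)$ if some function $\phi$, bounded with all its derivatives, satisfies $\omega_0-T\Ric(\omega_0)+\ddb\phi\ge c\omega_0$.

By Lemma \ref{crepant}, $M$ has a smooth volume form $\mu_1$ with $\ddb\log\mu_1\ge0$. Let $\chi$ be a compactly supported cutoff equal to $1$ on a large compact set. The form
\[
\Xi=-\Ric(\omega_0)+\ddb\big(\chi\log(\mu_1/\omega_0^n)\big)
\]
is nonnegative on that set and is $O(\rho^{-2})$ elsewhere. Hence $T\Xi+C_T\ddb p\ge0$ for $C_T$ large. Cutting $p$ off in $\{R\le\rho\le2R\}$ creates an error $O(R^{-a})$. For large $R$ we obtain a compactly supported $\phi$ satisfying the criterion with $c=1/2$.
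\end{proof}

\section{Proof of convergence theorem \ref{A}}\label{s5}
From now on $M$ is minimal.

\subsection{Reduction to a complex Monge-Amp\`ere equation}
Define
\[
\iota_\lambda\colon M\to\cZ,\qquad\iota_\lambda(x)=\tau_\lambda\cdot(q(x),1).
\]
Its image is the fibre over $\tau_\lambda$, and its projection to $\C^N$ is $\tau_\lambda F$. We pull back $\theta,\mu,\ell,\psi_\epsilon$ by $\iota_\lambda$ without changing notation. By Lemma \ref{crepant}, $\mu$ is then a smooth positive volume form on $M$. Put
\[
\omega_\lambda(t)=\lambda^{-2}\omega(\lambda^2t),\qquad u_\lambda(t)=\int_0^t\log\frac{\omega_\lambda(t')^n}{\mu}\,dt' .
\]
Then
\begin{equation}\label{MA}
\omega_\lambda(t)=\lambda^{-2}\omega_0+t\theta+\ddb u_\lambda,\qquad \dot u_\lambda=\log\frac{\omega_\lambda^n}{\mu},\qquad u_\lambda(0)=0 .
\end{equation}
Since $\partial_t(t\dot u_\lambda-u_\lambda)=-tR_{\omega_\lambda}\le n$, we have
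\begin{equation}\label{udot}
t\dot u_\lambda\le u_\lambda+nt .
\end{equation}

The map $\cZ\setminus B\to U$ is a submersion. A smooth tubular neighbourhood of $Z_\reg$ therefore gives embeddings of an exhaustion of $Z_\reg$ into the fibres over $\tau_\lambda$, converging smoothly to the inclusion. Composing them with $\iota_\lambda^{-1}$ defines $\Theta_{\lambda^2}$. All limits on $Z_\reg$ are taken through these maps. The complex structures converge, and by \eqref{Fconv} we have $\lambda^{-2}\omega_0\to\omega_\cC$ smoothly on $\{r>0\}$.

Fix $T>0$ and $A>0$ with $A^2>2C_*T$, and let $\Omega_\lambda=\{\rho\le A\lambda\}$. We always take $\lambda$ large, and constants do not depend on $\lambda$. The sets $\iota_\lambda(\Omega_\lambda)$ lie in a fixed compact set $\cK\subset\cZ$. Let $\hat r$ be a continuous extension of $r$ from $\cC'$ to $\C^N$. By \eqref{Fconv} and the bounds $|f_i|\le C\rho^{d_i}$,
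\begin{equation}\label{radius}
\rho/\lambda-\hat r\to0,\qquad\lambda^{-2}p_\pm-\hat r^2/2\to0\qquad\text{uniformly on }\Omega_\lambda .
\end{equation}
Lemmas \ref{Vfam} and \ref{infinity} give
\begin{equation}\label{bdry}
|\dot u_\lambda|+\tr_{\omega_\lambda}\theta\le C\qquad\text{on }\partial\Omega_\lambda\times[0,T].
\end{equation}

\subsection{A priori estimates}
We state the first estimate for a general barrier, as it will be used twice.

\begin{prop}\label{lower}
Let $\gamma$ be the pullback to $\Omega_\lambda$, by a holomorphic map, of a K\"ahler metric with bisectional curvature at most $C$. Let $\psi\le C$ be smooth outside an analytic set, along which it tends to $-\infty$. Assume that $\theta_\psi:=\theta+\ddb\psi$ satisfies
\[
\theta_\psi\ge c\gamma,\qquad\theta_\psi^n\ge ce^\psi\mu,
\]
and that $|\psi|+\tr_{\omega_\lambda}\gamma\le C$ on $\partial\Omega_\lambda\times[0,T]$. Then on $\Omega_\lambda\times(0,T]$,
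\begin{align}
u_\lambda&\ge t\psi+nt\log t-Ct,\label{lowu}\\
t\log\tr_{\omega_\lambda}\gamma&\le C+C(u_\lambda-t\psi).\label{schwarz}
\end{align}
\end{prop}
\begin{proof}
We drop the index $\lambda$. Put $\underline u=t\psi+n(t\log t-t)-C_1t$. For $C_1$ large, $u\ge\underline u$ on the parabolic boundary. A negative minimum of $u-\underline u$ would occur at an interior point with $t>0$, away from the poles. There $\omega\ge t\theta_\psi$, so $\dot u\ge n\log t+\psi+\log c>\partial_t\underline u$. This is impossible, which proves \eqref{lowu}.

Let $Q=\tr_\omega\gamma$ and $S=\tr_\omega\theta_\psi\ge cQ$. The parabolic Schwarz lemma \cite{ST} says that $(\partial_t-\Delta_\omega)\log Q\le CQ$ where $Q>0$. By \eqref{MA} and the arithmetic-geometric mean inequality,
\[
(\partial_t-\Delta_\omega)(u-t\psi)\ge\log\frac{\omega^n}{e^\psi\mu}-n+tS\ge tS-n\log S-C .
\]
So for $C_2$ large, the function $G=t\log Q-C_2(u-t\psi)$ satisfies
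\[
(\partial_t-\Delta_\omega)G\le(1+nC_2)\log S+C-tS .
\]
We have $\limsup_{t\to0}\sup G\le0$, and $G\le C$ on $\partial\Omega_\lambda$. For $t>0$, $G$ tends to $-\infty$ at the poles. At an interior maximum the last display gives $S\le Ct^{-2}$, and then \eqref{lowu} gives $G\le C$ there. This proves \eqref{schwarz}.
\end{proof}

For the upper bound we need to control the initial metric on the compact curves of $M$.

\begin{lemma}\label{blemma}
There are functions $b_\lambda$ on $M$, smooth apart from logarithmic poles contained in $q^{-1}(\Sing\widehat M)$, such that away from the poles
\begin{equation}\label{dominate}
\omega_0\le\ddb(p_++b_\lambda)+C\theta .
\end{equation}
Moreover $b_\lambda\le C\log\lambda$ on $\Omega_\lambda$, and $|b_\lambda|\le C_K\log\lambda$ on $\iota_\lambda^{-1}(K)$ for each compact $K\subset\cZ\setminus B$.
\end{lemma}
\begin{proof}
Apply the Chow lemma to $q$. We get an ideal on $\widehat M$, with zeros in $\Sing\widehat M$, whose blow-up is smooth and dominates $M$. Its zero set is projective, so the ideal is algebraic. Since $K_{\widehat M}$ is ample, there are finitely many algebraic sections $\varrho_j$ of some $m'K_{\widehat M}$ that have no common zero on $\widehat M_\reg$ and define an embedding of this blow-up in projective space. A large multiple $C_3$ of the resulting Fubini-Study form dominates $\omega_0$ over the compact set in Lemma \ref{psh}(2). So \eqref{dominate} holds for
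\[
b_\lambda=C_3\log\Big(\sum|\varrho_j|^2\big/\mu^{m'}\Big).
\]
Regard the $\varrho_j$ as sections of $m'K_{\cZ/U}$ over $\widehat M\times\T$ that are constant along $\T$. After multiplication by a monomial in $s$ they become regular on $\cZ$. Their common zeros in $\cZ\setminus B$ lie in $H$. By the Nullstellensatz, the ideal they generate locally contains a power of $s_1\cdots s_k$ on $\cZ\setminus B$. Each $|s_i(\tau_\lambda)|$ is a power of $\lambda$, so both bounds follow.
\end{proof}

\begin{prop}\label{upper}
For every $\delta>0$ there is a constant $C_\delta$ such that, for all large $\lambda$,
\[
u_\lambda\le2\delta+C_\delta t-\lambda^{-2}b_\lambda\qquad\text{on }\Omega_\lambda\times[0,T].
\]
\end{prop}
\begin{proof}
By \eqref{radius}, there is a smooth function $v$ on $\C^N$ such that $\delta\le v-\lambda^{-2}p_+\le2\delta$ on $\Omega_\lambda$ for all large $\lambda$. Set
\[
\overline u=v-\lambda^{-2}(p_++b_\lambda)+C_\delta t .
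\]
Since $\lambda^{-2}\log\lambda\to0$, Lemma \ref{blemma} and \eqref{bdry} give $u_\lambda\le\overline u$ on the parabolic boundary when $C_\delta$ is large. At the poles, $\overline u=+\infty$. At a positive maximum of $u_\lambda-\overline u$, \eqref{dominate} gives
\[
\omega_\lambda\le\lambda^{-2}\omega_0+t\theta+\ddb\overline u\le C(v)\,\theta .
\]
By \eqref{thetamu}, $\dot u_\lambda\le C'(v)$ there. This is impossible if $C_\delta>C'(v)$.
\end{proof}

\subsection{The limiting flow}
\begin{definition}\label{admissible}
Let $Z'$ be a connected component of $Z_\reg$. A smooth function $w$ on $Z'\times(0,\infty)$ is an \emph{admissible solution} if
\[
\omega_w:=t\theta+\ddb w>0,\qquad\dot w=\log(\omega_w^n/\mu),
\]
and the following two conditions hold.
\begin{enumerate}[label=(\roman*)]
\item For all $A,T,\delta>0$ there is a constant $C$ such that, on $\{r\le A\}\times(0,T]$,
\[
\delta t\ell-\delta-Ct\le w-r^2/2\le\delta+Ct .
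\]
\item There is a constant $C$ such that $|w-r^2/2-t\log(\omega_\cC^n/\mu)|\le Ct^2/r^2$ wherever $r^2\ge Ct$.
\end{enumerate}
\end{definition}

\begin{prop}\label{compactness}
Every sequence $\lambda\to\infty$ has a subsequence along which $\omega_\lambda$ converges in $C^\infty_{\rm loc}(Z_\reg\times(0,\infty))$ to $\omega_w$, for some admissible solution $w$.
\end{prop}
\begin{proof}
Apply Proposition \ref{lower} with $\psi=\psi_\epsilon$ and $\gamma=\theta$. Together with Proposition \ref{upper}, it bounds $u_\lambda$ and $\tr_{\omega_\lambda}\theta$ on compact subsets of $(\cZ\setminus B)\times(0,T]$. By \eqref{udot}, $\omega_\lambda^n\le C\mu$ on these sets, so $\omega_\lambda$ is uniformly equivalent to $\theta$ there. The interior estimates \cite{SW} and a diagonal argument in $A,T$ give a smooth subsequential limit $\omega_\infty$.

In particular $\dot u_\lambda$ converges locally uniformly for $t>0$. The two barriers show that $\limsup_\lambda|u_\lambda(t)|\to0$ locally uniformly as $t\to0$. Hence $u_\lambda$ converges locally uniformly. By \eqref{radius}, so does
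\[
w_\lambda:=u_\lambda+\lambda^{-2}p_- .
\]
Call its limit $w$. We have $\omega_\lambda=\lambda^{-2}\beta+t\theta+\ddb w_\lambda$, and \eqref{dominate} gives
\[
0\le\lambda^{-2}\beta\le C\lambda^{-2}\theta+\ddb\big(\lambda^{-2}(p_+-p_-+b_\lambda)\big).
\]
The function in the last bracket tends to $0$ locally uniformly on $Z_\reg$. So $\lambda^{-2}\beta\to0$ weakly, and $\omega_\infty=t\theta+\ddb w$. Thus $w$ is smooth and solves the equation. Condition (i) follows from \eqref{lowu}, Lemma \ref{barrier} and Proposition \ref{upper}. Condition (ii) follows by integrating the estimate of Lemma \ref{infinity} in time.
\end{proof}

\begin{prop}\label{unique}
Each component $Z'$ carries at most one admissible solution.
\end{prop}
\begin{proof}
Let $w_1,w_2$ be admissible. Fix $T$, and then a large $A$. On $\{r\le A\}$ fix one barrier $\psi_\epsilon$. For $C$ large, the function $\underline w=t\psi_\epsilon+n(t\log t-t)-Ct$ satisfies $\omega_{\underline w}>0$ and $\partial_t\underline w\le\log(\omega_{\underline w}^n/\mu)$. For $0<\eta<1$ put
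\[
G=(1-\eta)w_1+\eta\underline w-w_2-\eta t .
\]
For every $\delta<\eta\epsilon$, condition (i) gives
\[
G\le2\delta+C_\delta t+\eta nt\log t+(\eta\epsilon-\delta)t\ell .
\]
So $\limsup_{t\to0}\sup G\le0$, and $G\to-\infty$ at $\Sing Z$, locally uniformly in $t>0$. At an interior maximum with $t>0$ we would have $\omega_{w_2}\ge(1-\eta)\omega_{w_1}+\eta\omega_{\underline w}$. Concavity of $\log\det$ would then give $\partial_tG\le-\eta$, which is impossible. Hence $G\le\max\{0,\sup_{\{r=A\}}G\}$.

Let $\eta\to0$. By (ii), $w_1-w_2\le CT^2/A^2$ on $\{r\le A\}\times(0,T]$. Now let $A\to\infty$ and exchange $w_1$ and $w_2$. If $Z'$ lies in a projective component, there is no boundary term.
\end{proof}

Thus the whole family $\omega_\lambda$ converges to $\omega_w$. We set $\omega_Z=\omega_w(1)$. Changing $\mu$ or $\ell$ does not change the forms $\omega_w$ allowed by Definition \ref{admissible}, so $\omega_Z$ depends only on $Z$ and $g_\cC$. Since $\omega_\lambda(1)=\lambda^{-2}\omega(\lambda^2)$, this proves Theorem \ref{A}(a).

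\begin{prop}\label{soliton}
The metric $\omega_Z$ is a gradient expander with soliton field $X$. On the projective components it is K\"ahler-Einstein.
\end{prop}
\begin{proof}
Let $\tau\in\T_c\cdot\tau_\lambda$, so that $\tau^*r=r/\lambda$. Define
\[
w^\tau(t)=\lambda^2\tau^*w(t/\lambda^2)+t\log(\tau^*\mu/\mu)+nt\log\lambda^2 .
\]
Then $\omega_{w^\tau}(t)=\lambda^2\tau^*\omega_w(t/\lambda^2)$, and $w^\tau$ solves the same equation as $w$. It satisfies (i), because $\log(\tau^*\mu/\mu)$ and $\tau^*\ell-\ell$ are locally bounded on $Z$. It satisfies (ii), because $\lambda^2\tau^*\omega_\cC=\omega_\cC$. Hence $w^\tau=w$.

Taking $\tau=\tau_{\sqrt t}$ gives $\omega_w(t)=t\,\tau_{\sqrt t}^*\omega_Z$. Differentiating at $t=1$ gives
\[
\tfrac12\mathcal L_X\omega_Z=\Ric(\omega_Z)+\omega_Z .
\]
Taking $\tau\in\T_c$ shows that the volume form $\mu_Z=e^{w(1)}\mu$ is $JX$-invariant. Moreover $\ddb\log\mu_Z=\omega_Z$. Put $f=\frac12\mathcal L_X\mu_Z/\mu_Z$. Where $X\ne0$, choose coordinates with $X^{1,0}=\partial_1$, and let $e^\phi$ be the density of $\mu_Z$. Invariance gives $f=\partial_1\phi$, so $\partial_{\bar j}f=(g_Z)_{1\bar j}$. This says that $\nabla f=X$. The identity extends by continuity, and it is trivial on a component where $X\equiv0$.

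On a projective component $r\equiv0$. There the same argument applies with $\tau=\mathrm{id}$ and any $\lambda$. It gives $\omega_w(t)=t\omega_Z$, that is, $\Ric(\omega_Z)=-\omega_Z$.
\end{proof}

The decay of $g_Z-g_\cC$ is the limit of the estimate in Lemma \ref{infinity}. It remains to control the volume.

\begin{prop}\label{volume}
At time $t=1$,
\[
\lim_{L\to\infty}\limsup_{\lambda\to\infty}\int_{\Omega_\lambda\cap\{\ell<-L\}}\omega_\lambda^n=0 .
\]
\end{prop}
\begin{proof}
Put $\beta_\lambda=\lambda^{-2}\beta\ge0$, so that $\omega_\lambda=\beta_\lambda+\theta+\ddb w_\lambda$. Fix a small $\epsilon>0$ and a large $L_1$. On $\Omega_\lambda$ we have $w_\lambda\ge\epsilon\ell-C_\epsilon$, and $w_\lambda\le C(L_1)$ where $\ell\ge-L_1$. Let $\ell_\lambda$ be a regularized maximum of $\ell$ and a very negative constant, which may depend on $\lambda$. Then $\chi:=C_4\theta+\ddb\ell_\lambda\ge0$ for a fixed constant $C_4$, and we assume $2\epsilon C_4\le1$.

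There are constants $L_2,L$, independent of $\lambda$, such that the set $O=\{2\epsilon\ell_\lambda+L_2<w_\lambda\}$ satisfies
\[
\{\ell<-L\}\subset O\subset\{\ell<-L_1\}\qquad\text{in }\Omega_\lambda .
\]
Indeed, the upper bound on $w_\lambda$ fixes $L_2$, and the lower bound then fixes $L$. The truncation does not affect the first inclusion, because $w_\lambda$ is bounded for each fixed $\lambda$. The set $O$ stays away from $\partial\Omega_\lambda$, so the comparison principle \cite{BT} gives
\begin{equation}\label{compar}
\int_O\omega_\lambda^n\le\int_O(\beta_\lambda+\theta+2\epsilon\ddb\ell_\lambda)^n\le\int_O(\beta_\lambda+\theta+2\epsilon\chi)^n .
\end{equation}
Expand the last integrand. All terms are nonnegative, and we enlarge the domain to $\Omega_\lambda$ in each of them except $\theta^n$.

Let $\zeta$ be a fixed cutoff on $\C^N$, equal to $1$ near $\cC'\cap\{r=A\}$ and supported where $\hat r>A/2$. By Stokes' theorem we may replace $\chi$ by $C_4\theta+\ddb(\zeta\ell)$, which lies between $-C\theta$ and $C\theta$. So a term containing $\beta_\lambda^j$ and $\chi^i$ is at most $C\epsilon^iI_j$, where
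\[
I_j=\int_{\Omega_\lambda}\beta_\lambda^j\wedge\theta^{n-j}.
\]
For $j\ge1$, use Stokes' theorem again to replace $\theta$ by
\[
-\Ric(\omega_0)+\ddb\big(\zeta\log(\lambda^{2n}\mu/\omega_0^n)\big).
\]
This form is $O(\rho^{-2})$ with respect to $g_0$ on $\Omega_\lambda$. Therefore
\[
|I_j|\le C\lambda^{-2j}\int_{\Omega_\lambda}\rho^{-ja-2(n-j)}\omega_0^n\le C\lambda^{-ja}.
\]
By flatness and the reducedness of $Z$, the currents of integration over the fibres converge to $[Z]$ \cite{King}. Hence $I_0\le C$, and \eqref{compar} yields
\[
\limsup_{\lambda\to\infty}\int_{\Omega_\lambda\cap\{\ell<-L\}}\omega_\lambda^n\le\int_{Z\cap\cK\cap\{\ell\le-L_1\}}\theta^n+C\epsilon .
\]
Here $C$ does not depend on $\epsilon$ or $L_1$, so the right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For large $\lambda$, the set $\Omega_\lambda\cap\{\ell\ge-L\}$ lies in $\Theta_{\lambda^2}(K)$ for a fixed compact set $K\subset Z_\reg$. So Proposition \ref{volume} proves (c). It also shows that the volumes of the $\Omega_\lambda$ are bounded, so the projective components have finite volume by Fatou's lemma. The rest of (a) and (b) was proved above.
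\end{proof}

\subsection{Applications}
\begin{proof}[Proof of Corollary \ref{B}]
The set $Z\cap\{r\le A\}$ is the Hausdorff limit of the connected sets $\iota_\lambda(\Omega_\lambda)$, so $Z$ is connected. If $Z$ is smooth, then $Z=Z_0$, and for large $\lambda$ the set $\Omega_\lambda$ lies in the image under $\Theta_{\lambda^2}$ of a fixed compact set. Theorem \ref{A} bounds the curvature of $\omega_\lambda(1)$ on $\Omega_\lambda$, and Lemma \ref{infinity} bounds it elsewhere. The points $\iota_\lambda(x)$ converge, because their coordinates are constant multiples of powers of $\lambda$. The limit $g_Z$ is a complete AC gradient expander with cone $(\cC,g_\cC)$, and so it is the one in \cite{CDS}.

If $M$ is the smooth canonical model of $\cC$ and $\Phi$ inverts the resolution map, then $\cR=\cR_\cC$ and we may take $f_i=h_i$. In that case $\cV=\cC\times U$ and $\cZ=M\times U$.
\end{proof}

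\begin{proof}[Proof of Theorem \ref{Cthm}]
Let $\mathcal L=\mathcal O(D)$. The manifold $M$ is affine, and $\cR$ is its coordinate ring, filtered by the order of pole along $D$. So we may take $U=\C$ and $\cV=\Spec\bigoplus_jH^0(\overline M,\mathcal L^j)$, with $s=\sigma_D$. The total space of $\mathcal L^{-1}$ resolves $\cV$, and its canonical bundle is the pullback of the ample bundle $K_{\overline M}+D$. It is therefore $\cZ$. The divisor $\{s=0\}$ is the transverse union of $Z_0=N_D^{-1}$ and the zero section $Z_1=\overline M$.

For $j=0,1$, let $y_j=-\log|\varsigma_j|^2$, where $\varsigma_j$ defines $Z_j$. Choose the metrics so that $y_0+y_1+\log|s|^2$ is constant and both $y_j$ are large on $\cK$. Put
\[
\gamma=\theta-2\,\ddb\log(y_0y_1),\qquad\psi=2\log(y_0^{-1}+y_1^{-1}),\qquad y=\min\{y_0,y_1\}.
\]
Then $\gamma$ is a K\"ahler metric of Poincar\'e type on $\cK\setminus Z$, with bounded curvature \cite{Kob}. Along the fibres $y_0+y_1$ is constant, so $\theta+\ddb\psi=\gamma$ there.

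Near $D$, take coordinates $(x_0,x_1,x')$ with $s=x_0x_1$, and put $\zeta=\log x_1$. Along the fibres, uniformly in $s$,
\begin{equation}\label{model}
\gamma\asymp y^{-2}|d\zeta|^2+|dx'|^2,\qquad\mu\asymp|d\zeta\wedge dx'|^2 .
\end{equation}
Away from $D$ we have $\gamma\asymp\theta$ along the fibres, and $\psi$ is bounded. Hence $\gamma^n\asymp e^\psi\mu$ on $\Omega_\lambda$, and Proposition \ref{lower} applies to $(\psi,\gamma)$.

Since $F$ is an embedding, $b=C\log(1+|F|^2)$ satisfies $\omega_0\le\ddb(p_++b)$ for $C$ large. Moreover $\lambda^{-2}(p_++b)$ is bounded on $\Omega_\lambda$. Compare $u_\lambda$ with
\[
\overline u=C-\lambda^{-2}(p_++b)+t\psi+Ct .
\]
At an interior maximum of $u_\lambda-\overline u$ we have $\omega_\lambda\le t\gamma$, and hence $\dot u_\lambda\le\psi+C'$. For $C$ large this gives $u_\lambda\le\overline u$, so $u_\lambda\le t\psi+C$. Now \eqref{schwarz} bounds $\tr_{\omega_\lambda}\gamma$ for $\frac12\le t\le1$, and \eqref{udot} gives $\omega_\lambda^n\le C\gamma^n$ for these times. Therefore
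\begin{equation}\label{equiv}
C^{-1}\gamma\le\omega_\lambda(t)\le C\gamma\qquad\text{on }\Omega_\lambda\times[\tfrac12,1].
\end{equation}

Near a point of the neck with coordinate $\zeta_*$ and $y=y_*$, the substitution $\zeta=\zeta_*+cy_*\zeta'$ defines a holomorphic immersion of a fixed polydisc. By \eqref{model} and \eqref{equiv}, the flow is uniformly equivalent to the Euclidean metric on this polydisc. So \cite{SW} bounds the curvature of $\omega_\lambda(1)$ in the neck. Theorem \ref{A} and Lemma \ref{infinity} bound it elsewhere. This proves $|\Rm(g(t))|\le C/t$.

Passing to the limit in \eqref{equiv} shows that $g_Z$ has Poincar\'e type along $D$ on both components, so both are complete. On compact subsets of $M$, the maps $\iota_\lambda$ converge smoothly to the inclusion $M\subset Z_1$. A complete metric with $\Ric=-g$ is unique by Yau's Schwarz lemma, which proves (a). Statement (c) follows from Theorem \ref{A} and completeness.

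In case (b), the points $\iota_{\sqrt t}(x_t)$ approach $D$, so $y(x_t)\to\infty$. Since $|d\log y_j|_\gamma\le C$, the unit ball at $x_t$ lies in $\{y\ge c\,y(x_t)\}$. By \eqref{model} and \eqref{equiv}, this set has volume at most $C/y(x_t)$, which tends to $0$.
\end{proof}

\end{document}
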